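\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{problem}[prop]{Problem}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\def\H{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Prevalence of positive Lyapunov exponents for $\SL(2,\R)$ cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that positive Lyapunov exponents are prevalent among $\SL(2,\R)$
cocycles, in the usual regularity classes from H\"older to analytic, as soon
as the support of the invariant measure contains two exponentially asymptotic
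orbits.  This covers every measure of positive entropy of a $C^2$
diffeomorphism and every measure with infinite support on a subshift.  No
product structure is needed.  For Schr\"odinger cocycles, a single prevalent
set of potentials gives positivity at almost every energy for all such
measures and all non-zero couplings at once.  Over a subshift or an Axiom A
diffeomorphism, these potentials produce absolutely continuous spectrum only
along asymptotically periodic orbits.
\end{abstract}


\maketitle

\section{Introduction}

One can ask how common hyperbolic behavior is in a topological or in a
measure-theoretical sense, and the answers need not agree.  For $\SL(2,\R)$
cocycles of high regularity, the following is known:
\begin{enumerate}
\item Positive Lyapunov exponents are dense over every non-periodic base
\cite{A1},
\item Over a Diophantine translation, zero exponents are nevertheless
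non-negligible, by KAM theory \cite{DS},
\item Over a non-atomic ergodic hyperbolic measure with local product
structure, zero exponents are negligible \cite{V}.
\end{enumerate}
Local product structure is a form of independence between past and future.
It is available for special measures, such as equilibrium states, but not for
general invariant measures, even those of a horseshoe.  In this paper we show
that, for the purpose of prevalence, it can be replaced by the existence of a
single pair of asymptotic orbits.

Throughout, $X$ is a compact metric space of finite upper box dimension and
$f:X \to X$ is a bi-Lipschitz homeomorphism.  The main examples are
diffeomorphisms of compact manifolds, and subshifts over a finite alphabet
with the usual metric.  A continuous map $A:X \to \SL(2,\R)$ defines a
cocycle with iterates $A_n(x)=A(f^{n-1}(x)) \cdots A(x)$ and
$A_{-n}(x)=A_n(f^{-n}(x))^{-1}$.  Its Lyapunov exponent with respect to an
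invariant probability measure $\mu$ is
\be
L(\mu,A)=\lim_{n \to \infty} \frac 1n \int \ln \|A_n(x)\| d\mu(x).
\ee
The following problem arises from the discussion that closes \S 1.2 of
\cite{A1}.

\begin{problem} \label{prob}
Over which base dynamics does almost every cocycle have a positive Lyapunov
exponent?
\end{problem}

We call $(x,x')$ a {\it stable pair} if $x \neq x'$ and $d(f^n(x),f^n(x'))$
decays exponentially as $n \to +\infty$.  A compact invariant set $K$
contains a stable pair in each of the following cases (Lemma \ref{pairs}):
\begin{enumerate}
\item $f$ is a $C^2$ diffeomorphism and $f|K$ has positive topological
entropy,
\item $K$ is an infinite subshift or an infinite hyperbolic set, of any
entropy.
\end{enumerate}

To treat all regularity classes together we use the following notion.  A {\it
probe} is a sequence $w_i \in C^\alpha(X,\R)$, for some $0<\alpha \leq 1$,
such that $\sum \|w_i\|_\alpha<\infty$ and the closed linear span of the
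$w_i$ in $C^\alpha$ contains the Lipschitz functions.  We say that a property
holds for {\it almost every $v$} if, for every probe and every H\"older
function $v_*:X \to \R$, it holds for
\be \label{cube}
v_\xi=v_*+\sum_{i \in \N} \xi_i w_i
\ee
for almost every $\xi \in [0,1]^\N$, with respect to the product measure.

On a torus the $w_i$ can be non-zero multiples of the real trigonometric
monomials.  On a manifold they can be multiples of any sequence with dense
span in $C^\infty$, and on a subshift multiples of the indicators of
cylinders (take $\alpha<1$).  The multiples may decay as fast as we please.
Thus a property which holds for almost every $v$ is prevalent, in the sense
of \cite{HSY}, in the H\"older, $C^r$, smooth, Gevrey and analytic classes
alike.  Let
\be
R_\theta=\begin{pmatrix} \cos \theta&\sin \theta\\-\sin \theta&\cos \theta
\end{pmatrix}, \qquad
S_v(x)=\begin{pmatrix} 1&-v(x)\\0&1 \end{pmatrix}.
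\ee

\begin{thm} \label{general}
Let $A:X \to \SL(2,\R)$ be H\"older.  Almost every $v$ has the following
property: for every invariant probability measure $\mu$ whose support
contains a stable pair, $L(\mu,R_\theta S_v A)>0$ for almost every $\theta$.
\end{thm}

In particular, for each such $\mu$ and each H\"older $A$, multiplication by
the random function $R_\theta S_v$ produces a positive exponent almost
surely.  So positive exponents are prevalent in all the classes above.  For
$C^2$ base dynamics, the failure of prevalence found in KAM theory can only
occur at zero entropy.  Notice also the order of the quantifiers: the
exceptional set of $v$ does not depend on $\mu$.

\subsection{Schr\"odinger cocycles}

Given $v \in C(X,\R)$ and $x \in X$, let $H_{v,x}$ be the operator on
$\ell^2(\Z)$ defined by
\be
(H_{v,x} \phi)_n=\phi_{n+1}+\phi_{n-1}+v(f^n(x)) \phi_n.
\ee
We write $L(\mu,E-v)$ for the exponent of its cocycle of transfer matrices,
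\be \label{schcoc}
x \mapsto \begin{pmatrix} E-v(x)&-1\\1&0 \end{pmatrix}.
\ee
In \cite{A1} it is shown that, for a fixed non-periodic base, a prevalent
potential has a positive exponent on a dense set of energies.  A stable pair
allows us to reach almost every energy, and to let the measure and the
coupling vary.

\begin{thm} \label{sch}
Almost every $v$ has the following property: for every $\lambda \in \R
\setminus \{0\}$ and every invariant probability measure $\mu$ whose support
contains a stable pair, $L(\mu,E-\lambda v)>0$ for almost every $E \in \R$.
\end{thm}

For ergodic $\mu$, positivity at almost every energy is equivalent to the
almost sure absence of absolutely continuous spectrum.  The Kotani-Last
Conjecture predicted it whenever the potential is not almost periodic.  The
conjecture is false (\cite{A2}, \cite{VY}; see \cite{DLS} for a recent
account).  Over a hyperbolic base, however, a strong form of it holds for
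almost every sampling function, even for individual orbits.  Let $K^+(x)$ and
$K^-(x)$ denote the forward and backward limit sets of $x$.

\begin{thm} \label{orbits}
Almost every $v$ has the following property, for every $\lambda \in \R
\setminus \{0\}$ and every $x \in X$.  If both $K^+(x)$ and $K^-(x)$ contain
a stable pair, then $H_{\lambda v,x}$ has no absolutely continuous spectrum.
If $f$ is a subshift or an Axiom A diffeomorphism, then $H_{\lambda v,x}$ has
some absolutely continuous spectrum if and only if $x$ is forward or backward
asymptotic to a periodic orbit.
\end{thm}

For potentials taking finitely many values, the corresponding statement is
the theorem of Kotani \cite{K2} and Remling \cite{R}.  At weak coupling we
also obtain a result with no exceptional set of potentials.

\begin{thm} \label{weak}
Let $v$ be H\"older, and assume that $\supp \mu$ contains a stable pair
$(x,x')$ with $v(x) \neq v(x')$.  Then there is $\lambda_0>0$ such that, for
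$0<|\lambda|<\lambda_0$, we have $L(\mu,E-\lambda v)>0$ for almost every $E$.
\end{thm}

If $f$ is a $C^2$ diffeomorphism, the hypothesis holds whenever the process
$v \circ f^n$ has positive entropy.  For instance, it holds for every $v$
which is non-constant on $\supp \mu$ if $(f,\mu)$ is a $K$-system.

\subsection{Further comments}

The closest earlier results are those of Viana \cite{V} (following
\cite{BGV}) and of Avila, Damanik and Zhang \cite{ADZ}.  Both concern a fixed
measure with local product structure.  In that setting their conclusions are
stronger than ours: zero exponents have infinite codimension in \cite{V},
and, over a subshift of finite type with a fixed point, every non-constant
H\"older potential has only a discrete set of energies of zero exponent
\cite{ADZ}.  Their proofs combine the Invariance Principle, which goes back
to \cite{Le}, with an analysis of periodic orbits, and the product structure
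is what connects the two.  For a general non-periodic ergodic base,
positivity at almost every energy is known for generic continuous potentials
\cite{AD}, by an argument which uses the freedom of the $C^0$ topology.

Our starting point is Kotani's argument \cite{K2}, also used in \cite{DK}.
If the exponent vanishes on a set of energies of positive measure, then the
potential is reflectionless along every orbit in $\supp \mu$, and two
reflectionless potentials which agree on a half-line are equal.  Along a
stable pair a H\"older potential agrees only up to an exponentially small
error.  We show that an exact constraint survives.  For $\Im E>0$, let
$\phi$ and $\phi'$ be the solutions of $H_{v,x} \phi=E \phi$ and $H_{v,x'}
\phi'=E \phi'$ which decay at $-\infty$.  Then
\be \label{identity}
\sum_{n \in \Z} \big(v(f^n(x'))-v(f^n(x))\big) \phi_n \phi'_n=0
\ee
for all $E$ in some non-empty open subset of the upper half plane.

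Dynamically, (\ref{identity}) says that the stable holonomy preserves the
unstable direction of a complexified cocycle.  It is thus a form of the
Invariance Principle, but one which holds at parameters where the cocycle is
uniformly hyperbolic.  As in \cite{A1}, the gain from working at such
parameters is analytic dependence on $v$.  We prove that (\ref{identity})
imposes infinitely many independent conditions on $v$.  The measure has
disappeared from these conditions, and the pair $(x,x')$ ranges over a
finite-dimensional space.  A dimension count, of the kind used in
\cite{SYC}, then eliminates all pairs at once.

We do not solve Problem \ref{prob} completely.  The method says nothing about
systems without asymptotic orbits, such as the skew-shift.  Nor does it apply
to the question, which motivates \cite{A1}, of the density of positive metric
entropy among smooth area-preserving maps.

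\subsection{Outline of the paper}

Schr\"odinger and general cocycles are treated together.  In section
\ref{sec2} we prove (\ref{identity}) in the form of Theorem \ref{vanish}.
Section \ref{sec3} shows that the resulting equations are independent
(Theorem \ref{indep}).  The dimension count and the proofs of Theorems
\ref{general} to \ref{weak} are in section \ref{sec4}.

\section{An analytic obstruction to zero Lyapunov exponents} \label{sec2}

Let $J_0=\begin{pmatrix} 0&1\\0&0 \end{pmatrix}$ and
$J_1=\begin{pmatrix} 0&1\\-1&0 \end{pmatrix}$, so that $S_v=e^{-v J_0}$ and
$R_\theta=e^{\theta J_1}$.  For $z \in \C$ and $v \in C(X,\C)$, let
\be
A^{z,v}(x)=e^{z J} S_v(x) A(x).
\ee
We allow two choices of $(J,A)$.  In the {\it Schr\"odinger case}, $J=J_0$
and $A=-J_1$, so that $A^{E,v}$ is (\ref{schcoc}).  In the {\it rotation
case}, $J=J_1$ and $A:X \to \SL(2,\R)$ is any H\"older function.  We fix
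$0<\alpha \leq 1$ such that $A$ is $\alpha$-H\"older, and we write
$x_n=f^n(x)$ and $z=t+iy$.

\subsection{Complex parameters and uniform hyperbolicity}

We identify the line through $(m,1) \in \C^2$ with the point $m$ of the
Riemann sphere.  Let $\H$ be the upper half plane and $\overline \H$ its
closure in the sphere.  The matrix $e^{z J_0}$ acts as translation by $z$,
and $e^{z J_1}$ multiplies the coordinate $(m-i)/(m+i)$ by $e^{2iz}$.  It
follows in both cases that, for real $v$ and $z \in \H$, the matrix
$A^{z,v}(x)$ maps $\overline \H$ into itself and $A^{z,v}_2(x)$ maps
$\overline \H$ into $\H$.

Let $B \subset C(X,\C)$ be an open ball and $D$ an open disk with closure in
$\H$.  We call $B \times D$ {\it admissible} if there is a compact set $Q
\subset \H$ such that $A^{z,v}_2(x) \cdot \overline \H \subset Q$ for all $x
\in X$ and $(v,z) \in B \times D$.  Any small enough product neighborhood of
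a point of $C(X,\R) \times \H$ is admissible.  On an admissible set the
Schwarz Lemma shows that the cocycle is uniformly hyperbolic (see \cite{A1},
\S 2.1), with unstable and stable directions
\be \label{us}
u(x)=\lim_{n \to \infty} A^{z,v}_{2n}(x_{-2n}) \cdot i \in Q, \qquad
s(x)=\lim_{n \to \infty} A^{z,v}_{2n}(x)^{-1} \cdot (-i) \in -\H.
\ee
The convergence is exponential, uniformly in $x$, $v$ and $z$.  Hence $u$ and
$s$ are continuous in all variables and holomorphic in $(v,z)$.  We write
$u(x,z)$ when the dependence on $z$ matters.

Given $x$, define $\psi_n \in \C^2$ and $\tau_n,c_n \in \C$, for $n \in \Z$,
by
\be
\psi_n=A^{z,v}_n(x) \begin{pmatrix} u(x)\\1 \end{pmatrix}=
\tau_n \begin{pmatrix} u(x_n)\\1 \end{pmatrix}, \qquad
c_n=\tau_n^2 \big(A_{21}(x_n) u(x_n)+A_{22}(x_n)\big)^2,
\ee
where $(A_{21},A_{22})$ is the second row of $A$.  This row is real and $u
\in Q$, so $|c_n|/|\tau_n|^2$ is bounded away from $0$ and $\infty$.  By
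uniform hyperbolicity there are $C,\epsilon>0$ such that
\be \label{growth}
|\tau_{n+j}| \geq C^{-1} e^{\epsilon j} |\tau_n|, \qquad n \in \Z,\ j \geq 0.
\ee
Let
\be
G_0=\frac {1} {s-u}, \qquad G_1=\frac {1+u s} {s-u}=G_0+
\frac {1} {(-s^{-1})-(-u^{-1})}.
\ee
Both functions take values in $\H$.  We set $G=G_0$ in the Schr\"odinger case
and $G=G_1$ in the rotation case.

\begin{lemma} \label{vary}
Let $v$ be real and $z \in \H$.  If a dot denotes the derivative with respect
to $v$ in the direction $w \in C(X,\R)$, then
\be \label{udot}
\tau_n^2 \dot u(x_n)=-\sum_{j<n} c_j w(x_j).
\ee
Moreover, for $n \geq 0$,
\be \label{dy}
\frac {\partial} {\partial y} \ln |\tau_n|=\sum_{j=1}^n \Im G(x_j)+O(1),
\ee
uniformly in $x$ and $n$, and locally uniformly in $z$.
\end{lemma}

\begin{proof}
By the Cauchy estimates, the derivatives of $u$ with respect to the
parameters are bounded in $x$.  We have $\det(\dot \psi_n,\psi_n)=\tau_n^2
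\dot u(x_n)$, which tends to $0$ as $n \to -\infty$.  Put $\hat
\psi_n=S_v(x_n) A(x_n) \psi_n$.  Then $\psi_{n+1}=e^{zJ} \hat \psi_n$ and
$\dot \psi_{n+1}=A^{z,v}(x_n) \dot \psi_n-w(x_n) e^{zJ} J_0 \hat \psi_n$, so
\[
\det(\dot \psi_{n+1},\psi_{n+1})-\det(\dot \psi_n,\psi_n)=
-w(x_n) \det(J_0 \hat \psi_n,\hat \psi_n)=-c_n w(x_n).
\]
This gives (\ref{udot}).

Let $\varphi_n=A^{z,v}_n(x) (s(x),1)^T$, and let
\[
e_n=\frac {\det(\partial_z \psi_n,\varphi_n)} {\det(\psi_n,\varphi_n)}=
\frac {\partial_z \tau_n} {\tau_n}+\frac {\partial_z u(x_n)} {u(x_n)-s(x_n)}.
\]
Since $\partial_z \psi_n=A^{z,v}(x_{n-1}) \partial_z \psi_{n-1}+J \psi_n$, we
get
\[
e_n-e_{n-1}=\frac {\det(J \psi_n,\varphi_n)} {\det(\psi_n,\varphi_n)}=
-G(x_n).
\]
As $\partial_y \ln |\tau_n|=\Re (i \partial_z \tau_n/\tau_n)$, (\ref{dy})
follows.
\end{proof}

\subsection{Reflectionless sets}

Here $v \in C(X,\R)$ is fixed.  The two lemmas below belong to Kotani Theory,
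and we include proofs in the form that we need.  Let
\be
a=\frac {u-i} {u+i}, \qquad b=\frac {s+i} {s-i}.
\ee
For each $x$, these are holomorphic functions from $\H$ to the unit disk
$\D$, so they have boundary values $a(x,t)$ and $b(x,t)$ at almost every $t
\in \R$.  Let $\omega_z$ be the harmonic measure on $\R$ seen from $z \in
\H$.  The Poisson kernels span a dense subspace of $L^1(\R)$.  So if
holomorphic functions $\H \to \D$ converge pointwise, their boundary values
converge weakly-$*$ in $L^\infty(\R)$.

Let $Z \subset \R$ have positive Lebesgue measure.  A compact invariant set
$K$ is {\it reflectionless on $Z$} if for every $x \in K$,
\be \label{refl}
a(x,t)=\overline {b(x,t)} \quad \text{for almost every } t \in Z.
\ee
Equivalently, $u(x,t)=\overline {s(x,t)}$.  We say that $K$ is {\it
reflectionless for $v$} if this holds for some $Z$ of positive measure.

\begin{lemma} \label{kotani}
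If $L(\mu,A^{t,v})=0$ for all $t \in Z$, then $\supp \mu$ is reflectionless
on $Z$.
\end{lemma}

\begin{proof}
By the remark on weak-$*$ convergence, the set of $x$ satisfying (\ref{refl})
is closed.  It is therefore enough to prove (\ref{refl}) for $\mu$-almost
every $x$.  In the Schr\"odinger case this is Kotani's theorem (\cite{K1},
\cite{S}), applied to the ergodic components of $\mu$.

In the rotation case we follow the same scheme, as in \cite{AK}.  Let
$L(z)=L(\mu,A^{z,v})$.  The logarithm of the derivative of the projective
action at $u$ has mean $-2L(z)$, and the same holds for the inverse cocycle
at $s$.  We compute these derivatives in the Poincar\'e metric, for which the
real factors are isometries.  For both $g=e^y a$ and $g=e^{-y} b$ we obtain
\be \label{kot1}
2 L(z)=2y+\int \ln \frac {1-e^{-2y} |g|^2} {1-e^{2y} |g|^2} d\mu \geq
2y \int q(g) d\mu, \qquad q(g)=\frac {1+|g|^2} {1-|g|^2},
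\ee
where the inequality follows by expanding in powers of $|g|^2$.  On the other
hand $\partial_y L=\int \Im G_1 d\mu$ by (\ref{dy}).  Since
$G_1=i(1+ab)/(1-ab)$, we have
\[
\Im G_1=\frac {q(e^y a)+q(e^{-y} b)} {2}
\left (1-\frac {|e^y a-e^{-y} \overline b|^2} {|1-ab|^2} \right ).
\]
With (\ref{kot1}) and $q \geq 1$, this gives
\be \label{kot2}
\frac 14 \int |e^y a-e^{-y} \overline b|^2 d\mu \leq
\frac {L(z)} {y}-\partial_y L(z).
\ee
For $t \in Z$, upper semicontinuity gives $L(t+iy) \to 0$ as $y \to 0$.  The
positive harmonic function $\partial_y L$ has a finite limit at almost every
$t$.  So the right side of (\ref{kot2}) tends to $0$ for almost every $t \in
Z$, and we conclude by Fatou's Lemma and Fubini's Theorem.
\end{proof}

\begin{lemma} \label{bound}
If $K$ is reflectionless on $Z$, then
\[
\sup_{x \in K} \, \sup_{n \geq 0} \int_Z \|A^{t,v}_n(x)\| d\omega_i(t)<\infty.
\]
\end{lemma}

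\begin{proof}
Let $x \in K$.  The functions $u$ and $G_0$ map $\H$ to $\H$, so their
boundary values are finite almost everywhere.  By (\ref{refl}), $u(x,t) \in
\H$ for almost every $t \in Z$, and there
\[
\Im G_1(x,t)=\frac {1+|u|^2} {2 \Im u}=\cosh d_\H(u(x,t),i),
\]
where $d_\H$ is the hyperbolic distance.  Recall that $\|M\|^2=e^{d_\H(i,M
\cdot i)}$ for $M \in \SL(2,\R)$.  Since $A^{t,v}_n(x)$ takes $u(x,t)$ to
$u(x_n,t)$, the triangle inequality gives
\[
\|A^{t,v}_n(x)\| \leq \Im G_1(x,t)+\Im G_1(x_n,t).
\]
Finally, $\int \Im G_1(x,t) d\omega_i(t) \leq \Im G_1(x,i)$, which is bounded
in $x$.
\end{proof}

\subsection{The Wronskian of a stable pair}

For $p=(x,x') \in X \times X$ we mark with a prime the objects associated to
$x'$, and we set
\be \label{Wn}
W_n(v,z,p)=\det(\psi_n,\psi'_n)=\tau_n \tau'_n \big(u(x_n)-u(x'_n)\big).
\ee
When it exists, we write $F(v,z,p)=\lim_{n \to \infty} W_n(v,z,p)$.  In the
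Schr\"odinger case, $F$ is the left side of (\ref{identity}).

A {\it box} is a quadruple $(\delta,N,B,D)$, where $\delta>0$, $N \geq 1$ is
an integer and $B \times D$ is admissible.  We associate to it the number
$\gamma=\alpha \delta/5$, and the compact set $P$ of all pairs $(x,x')$ such
that
\be \label{box}
d(x_n,x'_n) \leq \delta^{-1} e^{-\delta n}, \qquad
\|A^{z,v}_N(x_n)\|,\ \|A^{z,v}_N(x'_n)\| \leq e^{\gamma N}
\ee
for all $n \geq 0$ and all $(v,z) \in B \times D$.

\begin{lemma} \label{regular}
Given a box, there are $C>0$ and $0<\eta \leq 1$ such that the following
holds for $v \in B \cap C^\alpha(X,\C)$, $z \in D$ and $p \in P$.  The limit
$F$ exists, and
\be \label{tail}
|F-W_n| \leq C (1+\|v\|_\alpha) e^{-3 \gamma n}, \qquad n \geq 0.
\ee
It is jointly continuous, holomorphic in $(v,z)$ (for the $C^\alpha$ norm on
$v$), and $\eta$-H\"older in $p$ with constant $C(1+\|v\|_\alpha)$.
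\end{lemma}

\begin{proof}
Let $M=1+\|v\|_\alpha$.  By (\ref{box}), $\|\psi_n\|,\|\psi'_n\| \leq C
e^{\gamma n}$ and
\be \label{diff}
\|A^{z,v}(x'_n)-A^{z,v}(x_n)\| \leq C M e^{-5 \gamma n}.
\ee
Since
\[
W_{n+1}-W_n=\det \big(\psi_{n+1},(A^{z,v}(x'_n)-A^{z,v}(x_n)) \psi'_n\big),
\]
we get (\ref{tail}), and with it continuity and holomorphy.

For the last claim we use an elementary fact.  Suppose that, for each $n$, a
function is within $M e^{-c n}$ of a $\beta$-H\"older function with constant
$M e^{c' n}$.  Then it is $\beta c/(c+c')$-H\"older, with constant $O(M)$.
Since $f^{-1}$ is Lipschitz, the $n$-th approximant to $u$ in (\ref{us}) is
$\alpha$-H\"older with constant $M C^{n+1}$.  So $u$ is $\eta_0$-H\"older
with constant $C M$, where $0<\eta_0 \leq \alpha$ depends only on the box.
Since $f$ is Lipschitz, $W_n$ is then $\eta_0$-H\"older with constant $M
C^{n+1}$.  Now apply the same fact to (\ref{tail}).
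\end{proof}

Fix a countable dense subset of $C(X,\R)$.  We call a box {\it rational} if
the center of $B$ belongs to this subset, and $\delta$, both radii and the
coordinates of the center of $D$ are rational.  There are countably many
rational boxes.  Every stable pair satisfies the first inequality of
(\ref{box}) for all small $\delta>0$.

\begin{thm} \label{vanish}
Let $v \in C^\alpha(X,\R)$ and let $K$ be reflectionless on $Z$.  Let
$p=(x,x') \in K \times K$ satisfy $d(x_n,x'_n) \leq \delta^{-1} e^{-\delta
n}$ for $n \geq 0$, with $\delta$ rational.  Then there is a rational box
$(\delta,N,B,D)$ such that $v \in B$, $p \in P$ and
\be
F(v,z,p)=0 \quad \text{for every } z \in D.
\ee
The disk $D$ can be chosen in any given neighborhood of $Z$ in $\C$.
\end{thm}

\begin{proof}
By Lemma \ref{bound}, $\sum_{n \geq 0} (1+n)^{-2} \|A^{t,v}_n(x)\|$ is finite
for almost every $t \in Z$.  So there is a bounded set $Z' \subset Z$ of
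positive measure on which $\|A^{t,v}_n(x)\| \leq C(1+n)^2$ for all $n \geq
0$.  Hence
\be \label{poly}
\|A^{t,v}_{j-n}(x_n)\| \leq C (1+j)^4, \qquad t \in Z', \quad 0 \leq n \leq j.
\ee

We first compare the stable directions on $Z'$.  For $0 \leq n \leq j$ and $z
\in \H$, let
\[
s_{n,j}(z)=A^{z,v}_{j-n}(x_n)^{-1} \cdot s(x'_j,z) \in -\H, \qquad
b_{n,j}=\frac {s_{n,j}+i} {s_{n,j}-i}.
\]
Then $b_{n,n}=b(x'_n,\cdot)$.  By uniform hyperbolicity, $b_{n,j} \to
b(x_n,\cdot)$ pointwise in $\H$ as $j \to \infty$.  The points $s_{n,j}$ and
$s_{n,j+1}$ are the images under $A^{z,v}_{j-n}(x_n)^{-1}$ of $s(x'_j)$ and
of $A^{z,v}(x_j)^{-1} A^{z,v}(x'_j) \cdot s(x'_j)$.  For bounded $z$, the
spherical distance between the last two points is $O(e^{-5 \gamma j})$.  A
matrix $M \in \SL(2,\C)$ expands spherical distances by at most $\|M\|^2$, so
(\ref{poly}) gives
\[
|b_{n,j+1}(t)-b_{n,j}(t)| \leq C (1+j)^8 e^{-5 \gamma j} \quad
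\text{for almost every } t \in Z'.
\]
Thus $b_{n,j}$ converges in $L^\infty(Z')$ as $j \to \infty$, and the limit
must be the weak-$*$ limit $b(x_n,\cdot)$.  Summing over $j$ and using
(\ref{refl}), we get
\[
|a(x_n,t)-a(x'_n,t)|=|b(x_n,t)-b(x'_n,t)| \leq C (1+n)^8 e^{-5 \gamma n}
\]
for almost every $t \in Z'$.

A bounded holomorphic function $g$ on $\H$ satisfies $\ln |g(z)| \leq \int
\ln |g| d\omega_z$.  Applying this to $a(x_n,\cdot)-a(x'_n,\cdot)$, we obtain
\be \label{two}
|a(x_n,z)-a(x'_n,z)| \leq C (1+n)^8 e^{-5 \gamma n/2} \quad \text{whenever }
\omega_z(Z')>1/2.
\ee

Next we bound the growth of the cocycle over $K$.  In the Schr\"odinger case
$A^{z,v}_n$ is a polynomial in $z$, and in the rotation case $e^{inz}
A^{z,v}_n$ is bounded on $\H$.  In both cases, for $\tilde x \in K$,
\[
\ln \|A^{z,v}_n(\tilde x)\| \leq n y+\int \ln \|A^{t,v}_n(\tilde x)\|
d\omega_z(t).
\]
For fixed $z$, the integral over $Z'$ is bounded in $n$ and $\tilde x$, by
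Lemma \ref{bound}.  Elsewhere the integrand is at most $C_0 n \ln (2+|t|)$,
with $C_0$ independent of $z$.  Therefore
\be \label{limsup}
\limsup_{n \to \infty} \frac 1n \sup_K \ln \|A^{z,v}_n\| \leq
y+C_0 \int_{\R \setminus Z'} \ln (2+|t|) d\omega_z(t).
\ee
By Fatou's Theorem, as $z$ tends vertically to almost any point of $Z'$, the
right side of (\ref{limsup}) tends to $0$ and $\omega_z(Z')$ tends to $1$.
So there are $z_0 \in \H$, in any given neighborhood of $Z$, and $N \geq 1$
such that
\[
\sup_K \|A^{z_0,v}_N\|<e^{\gamma N}, \qquad \omega_{z_0}(Z')>1/2.
\]
Choose a rational box $(\delta,N,B,D)$ with $(v,z_0) \in B \times D$, so
small that both inequalities persist on $B \times D$.  Then $p \in P$.  For
$z \in D$, (\ref{Wn}) and (\ref{two}) give
$|W_n(v,z,p)| \leq C (1+n)^8 e^{2 \gamma n} e^{-5 \gamma n/2}$, which tends
to $0$.
\end{proof}

\section{Infinite codimension} \label{sec3}

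We call a stable pair $(x,x')$ {\it proper} if $x$ is not periodic and $x'$
is not in the orbit of $x$.

\begin{lemma} \label{proper}
A compact invariant set which contains a stable pair contains a proper one.
\end{lemma}

\begin{proof}
Distinct periodic points are not asymptotic, so we may assume that $x$ is not
periodic.  Suppose that $x'=f^k(x)$.  Exchanging the points if necessary, we
may assume $k>0$.  Then $d(x_n,x_{n+k})$ decays exponentially, so $x_{nk}$
converges exponentially fast to a fixed point $\tilde x$ of $f^k$.  Since $f$
is Lipschitz, $(x,\tilde x)$ is a stable pair, and it is proper.
\end{proof}

The aim of this section is the following result.

\begin{thm} \label{indep}
Fix a box, $v \in B \cap C^\alpha(X,\R)$ and a proper stable pair $p \in P$.
Let $z_1,\dots,z_k \in D$ be distinct points with the same real part, such
that $F(v,z_l,p)=0$ for all $l$.  Then the functionals
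\[
w \mapsto \partial_v F(v,z_l,p) \cdot w, \qquad 1 \leq l \leq k,
\]
restricted to real Lipschitz functions $w$, are linearly independent over
$\C$.
\end{thm}

We start by computing these functionals.

\begin{lemma} \label{deriv}
Fix a box, $v \in B \cap C^\alpha(X,\R)$, $z \in D$ and $p \in P$.  If
$F(v,z,p)=0$, then there is $\kappa \in \C \setminus \{0\}$ such that
$|\kappa c_n-\kappa^{-1} c'_n| \leq C e^{-\gamma n}$ for $n \geq 0$, and
\be \label{dF}
\partial_v F(v,z,p) \cdot w=-\sum_{n \in \Z}
\big(\kappa c_n w(x_n)-\kappa^{-1} c'_n w(x'_n)\big), \qquad
w \in C^\alpha(X,\R).
\ee
\end{lemma}

\begin{proof}
Let $n \geq 0$.  By (\ref{tail}), $|W_n| \leq C e^{-3 \gamma n}$.  By
(\ref{growth}), $|\tau_n|$ and $|\tau'_n|$ are bounded below, so
\be \label{uu}
|u(x_n)-u(x'_n)| \leq C e^{-3 \gamma n}.
\ee
The ratio $\tau_{n+1}/\tau_n$ is the second coordinate of $A^{z,v}(x_n)
(u(x_n),1)^T$, and it is bounded away from $0$.  Hence, by (\ref{diff}) and
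(\ref{uu}), the non-zero numbers $\kappa_n=\tau'_n/\tau_n$ satisfy
$\kappa_{n+1}/\kappa_n=1+O(e^{-3 \gamma n})$.  So $\kappa_n=\kappa+O(e^{-3
\gamma n})$ for some $\kappa \neq 0$.  It follows that $c'_n=\kappa^2 c_n
(1+O(e^{-3 \gamma n}))$.  As $|c_n| \leq C e^{2 \gamma n}$, this gives the
first claim.

Differentiating (\ref{Wn}) in the direction $w$ and using (\ref{udot}), we
get
\[
\dot W_n=\left (\frac {\dot \tau_n} {\tau_n}+\frac {\dot \tau'_n} {\tau'_n}
\right ) W_n-\kappa_n \sum_{j<n} c_j w(x_j)+\kappa_n^{-1} \sum_{j<n} c'_j
w(x'_j).
\]
The factor in front of $W_n$ is $O(n)$, so the first term tends to $0$.  Both
sums are $O(e^{2 \gamma n})$, so replacing $\kappa_n$ by $\kappa$ causes an
error $O(e^{-\gamma n})$.  Finally $\dot W_n \to \dot F$, because the
holomorphic functions $W_n$ converge locally uniformly.
\end{proof}

The weights in (\ref{dF}) are not summable, so the functional is not given by
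a finite measure, and one cannot simply isolate an atom.  Sums of this kind
can vanish identically.  For instance, Sturmian subshifts contain stable
pairs with $\sum_n (w(x_n)-w(x'_n))=0$ for every locally constant $w$
\cite{BLS}.  What prevents such cancellation here is the exponential growth
of the weights.

\begin{lemma} \label{dipole}
Let $(x,x')$ be a proper stable pair.  Let $g_n,g'_n \in \C$, $n \in \Z$,
satisfy
\[
M=\sum_{n<0} (|g_n|+|g'_n|)+\sum_{n \geq 0} |g_n-g'_n|<\infty, \qquad
\sum_{n \geq 0} |g_n| d(x_n,x'_n)<\infty.
\]
Assume that there are $n_0 \geq 0$ and $j_0 \geq 1$ such that $|g_{n+j}| \geq
3 |g_n|>0$ for all $n \geq n_0$ and $j \geq j_0$.  Then
\[
T(w)=\sum_{n \in \Z} \big(g_n w(x_n)-g'_n w(x'_n)\big)
\]
is non-zero for some Lipschitz function $w:X \to \R$.
\end{lemma}

\begin{proof}
Let $U_r$ be the open ball of radius $r$ around $x_{n_0}$, and let $\chi_r$
be its indicator function.  Since $x$ is not periodic, we can choose $r_0>0$
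such that $f^j(U_{2 r_0})$ does not meet $U_{2 r_0}$ for $0<j<j_0$.  Choose
$n_1 \geq n_0$ such that $d(x_n,x'_n)<r_0$ for $n \geq n_1$.

Let $\sigma_n(r)=\chi_r(x_n)-\chi_r(x'_n)$.  Then $\int_0^{r_0} |\sigma_n(r)|
dr \leq d(x_n,x'_n)$.  So for almost every $r \in (0,r_0)$, only finitely
many $n \geq 0$ have $\sigma_n(r) \neq 0$, and
\be \label{Tchi}
T(\chi_r)=\sum_{n \geq 0} g_n \sigma_n(r)+\rho(r),
\ee
where
\[
\rho(r)=\sum_{n \geq 0} (g_n-g'_n) \chi_r(x'_n)+
\sum_{n<0} \big(g_n \chi_r(x_n)-g'_n \chi_r(x'_n)\big), \qquad
|\rho(r)| \leq M.
\]
These series converge absolutely in $L^1(0,r_0)$.  For every interval $I
\subset (0,r_0)$, the function $\int_I \chi_r dr$ is Lipschitz.  If the lemma
is false, it follows that $T(\chi_r)=0$ for almost every $r \in (0,r_0)$.

Consider such an $r$.  If $n \geq n_1$ and $\sigma_n(r) \neq 0$, then $x_n
\in U_{2 r_0}$.  So these indices are at least $j_0$ apart.  If there are
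any, and $n(r)$ is the largest, then
\[
\Big |\sum_{n \geq n_1} g_n \sigma_n(r) \Big | \geq
|g_{n(r)}| \Big (1-\frac 13-\frac 19-\cdots \Big )=\frac 12 |g_{n(r)}|.
\]
By (\ref{Tchi}), $|g_{n(r)}| \leq 2 M+2 \sum_{0 \leq n<n_1} |g_n|$.  Since
$|g_n| \to \infty$, there is $n_2 \geq n_1$, independent of $r$, such that
$\sigma_n(r)=0$ for all $n>n_2$.  Thus
\[
\sum_{n=0}^{n_2} g_n \sigma_n(r)+\rho(r)=0 \quad
\text{for almost every } r \in (0,r_0).
\]
Now let $r \to 0$.  Since the pair is proper, $x_{n_0}$ differs from every
$x'_n$ and from every $x_n$ with $n \neq n_0$.  So the finite sum tends to
$g_{n_0}$, and $\rho(r) \to 0$ by dominated convergence.  Hence $g_{n_0}=0$,
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{indep}}

Order the $z_l$ by increasing imaginary part, and consider a non-trivial
linear combination of the functionals, with coefficients $\beta_l$.
Discarding the last points if necessary, we may assume that $\beta_k \neq 0$.
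By Lemma \ref{deriv}, the combination equals $-T$, where $T$ is as in Lemma
\ref{dipole} with
\[
g_n=\sum_l \beta_l \kappa(z_l) c_n(z_l), \qquad
g'_n=\sum_l \beta_l \kappa(z_l)^{-1} c'_n(z_l).
\]
The summability conditions follow from (\ref{growth}), from Lemma
\ref{deriv}, and from $2 \gamma<\delta$.

The continuous function $\Im G$ has a positive lower bound for $x \in X$ and
$z$ in the segment $[z_1,z_k]$.  Integrating (\ref{dy}) along this segment,
we see that $\tau_n(z_l)/\tau_n(z_k) \to 0$ as $n \to \infty$, for each
$l<k$.  Hence
\[
g_n=\beta_k \kappa(z_k) c_n(z_k) (1+o(1)),
\]
and (\ref{growth}) at $z_k$ gives the growth condition.  By Lemma
\ref{dipole}, the combination does not vanish on Lipschitz functions.
\qed

\section{Prevalence of positive Lyapunov exponents} \label{sec4}

Theorems \ref{general}, \ref{sch} and \ref{orbits} follow from the next
statement, which is valid in both the Schr\"odinger and the rotation case.

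\begin{thm} \label{main}
Almost every $v$ has the following property: for every $\lambda \in \R
\setminus \{0\}$, no set which is reflectionless for $\lambda v$ contains a
stable pair.
\end{thm}

\begin{proof}
Fix a probe and a H\"older function $v_*$.  A probe remains a probe when
$\alpha$ is decreased, so we may use the same $\alpha$ for the probe, for
$v_*$ and for $A$.  The map $\xi \mapsto v_\xi$ of (\ref{cube}) is continuous
from $[0,1]^\N$ to $C^\alpha$.  Let $\Delta$ be the upper box dimension of
$X$.

For each rational box, let $\eta$ be given by Lemma \ref{regular}.  Choose an
integer
\be \label{k}
k>(1+2 \Delta)/\eta
\ee
and distinct points $z_1,\dots,z_k \in D$ with the same real part.  On the
open subset of $[0,1]^\N \times \R \times P$ where $\lambda v_\xi \in B$,
define
\[
\Phi(\xi,\lambda,p)=\big(F(\lambda v_\xi,z_l,p)\big)_{1 \leq l \leq k} \in
\C^k.
\]
By Lemma \ref{regular} and the Cauchy estimates, $\Phi$ and each
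$\partial_{\xi_i} \Phi$ are continuous, and $\Phi$ is locally $\eta$-H\"older
in $(\lambda,p)$.  For $I \subset \N$ of cardinality $k$, let $\Sigma_I$ be
the set where $\Phi=0$ and the vectors $\partial_{\xi_i} \Phi$, $i \in I$,
are linearly independent.  It is locally closed in a $\sigma$-compact metric
space, so its projection $\Xi_I$ to $[0,1]^\N$ is $\sigma$-compact.

We claim that if the conclusion fails for $v_\xi$, then $\xi \in \Xi_I$ for
some rational box and some $I$.  Indeed, Lemma \ref{proper} and Theorem
\ref{vanish} give $\lambda \neq 0$, a rational box and a proper pair $p \in
P$ with $\Phi(\xi,\lambda,p)=0$.  The functionals $\partial_v F(\lambda
v_\xi,z_l,p)$ are continuous on $C^\alpha$.  So a linear combination of them
which vanishes on every $w_i$ vanishes on all Lipschitz functions, and is
trivial by Theorem \ref{indep}.  Thus the vectors
\[
\partial_{\xi_i} \Phi=\lambda \big(\partial_v F(\lambda v_\xi,z_l,p) \cdot
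w_i\big)_{1 \leq l \leq k}, \qquad i \in \N,
\]
span $\C^k$.  This proves the claim.

There are countably many sets $\Xi_I$, so it remains to show that each has
measure zero.  By Fubini's Theorem we may freeze the coordinates $\xi_i$ with
$i \notin I$, and regard $\xi$ as a point of $[0,1]^k$.  At a point of
$\Sigma_I$ the derivative $\partial_\xi \Phi$ is injective on $\R^k$.  By
continuity of the derivative, this point has a product neighborhood $U$ on
which
\[
|\xi-\tilde \xi| \leq C |\Phi(\xi,\lambda,p)-\Phi(\tilde \xi,\lambda,p)|.
\]
If $(\xi,\lambda,p)$ and $(\tilde \xi,\tilde \lambda,\tilde p)$ both lie in
$\Sigma_I \cap U$, and $U$ is small, we conclude that
\[
|\xi-\tilde \xi| \leq C |\Phi(\tilde \xi,\tilde \lambda,\tilde p)-
\Phi(\tilde \xi,\lambda,p)| \leq
C' \big(|\lambda-\tilde \lambda|+d(p,\tilde p)\big)^\eta.
\]
So the projection of $\Sigma_I \cap U$ to $[0,1]^k$ is the image of a subset
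of $\R \times X \times X$ under an $\eta$-H\"older map.  Its Hausdorff
dimension is at most $(1+2 \Delta)/\eta$, and by (\ref{k}) it has measure
zero.  Countably many such neighborhoods $U$ cover $\Sigma_I$.
\end{proof}

We next verify the sufficient conditions for the existence of stable pairs
which were stated in the introduction.

\begin{lemma} \label{pairs}
Let $K$ be a compact invariant set.
\begin{enumerate}
\item Suppose that $f$ is a $C^2$ diffeomorphism.  If $f|K$ has positive
topological entropy, then $K$ contains a stable pair.  If $v$ is continuous
and the process $v \circ f^n$ has positive entropy for $\mu$, then $\supp
\mu$ contains a stable pair $(x,x')$ with $v(x) \neq v(x')$.
\item If $K$ is an infinite subshift or an infinite hyperbolic set, then it
contains a stable pair.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $W^s(x)$ be the set of points exponentially forward asymptotic to
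$x$.  By Theorem B of \cite{LY}, for any invariant probability measure $\mu$
of a $C^2$ diffeomorphism, the measurable sets which are unions of sets
$W^s(x)$ form the Pinsker $\sigma$-algebra, modulo null sets.  Suppose that
$v(x)=v(x')$ for all stable pairs in $\supp \mu$.  Then each set $\{v>c\}
\cap \supp \mu$ differs from its $W^s$-saturation only outside $\supp \mu$.
So $v$ is measurable for the Pinsker $\sigma$-algebra, and the process has
zero entropy.  If $K$ contains no stable pair, this applies to every
continuous $v$ and every $\mu$ supported in $K$.  Then all these measures
have zero entropy, and so does $f|K$, by the variational principle.

(2) A homeomorphism of an infinite compact metric space is never positively
expansive (see \cite{CK}).  So for every $\epsilon>0$ there are distinct
$x,x' \in K$ with $d(x_n,x'_n) \leq \epsilon$ for all $n \geq 0$.  For small
$\epsilon$ they lie in the same local stable set, which is contracted
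exponentially.
\end{proof}

\subsection{Proofs of Theorems \ref{general} and \ref{sch}}

Let $v$ be as in Theorem \ref{main}, let $\lambda \neq 0$, and let $\supp
\mu$ contain a stable pair.  Then $\supp \mu$ is not reflectionless for
$\lambda v$.  By Lemma \ref{kotani}, $L(\mu,A^{t,\lambda v})>0$ for almost
every $t$.  The rotation case with $\lambda=1$ is Theorem \ref{general}, and
the Schr\"odinger case is Theorem \ref{sch}.
\qed

\subsection{Proof of Theorem \ref{orbits}}

We use Remling's theorem \cite{R}: if a half-line Schr\"odinger operator with
bounded potential has absolutely continuous spectrum with essential support
$Z$, then every limit of shifts of its potential to infinity satisfies
(\ref{refl}).

Let $v$ be as in Theorem \ref{main}, and suppose that $H_{\lambda v,x}$ has
some absolutely continuous spectrum.  This operator is a finite rank
perturbation of the direct sum of its two half-line restrictions, so one of
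them has some too.  By Remling's theorem, $K^+(x)$ or $K^-(x)$ is
reflectionless for $\lambda v$, and therefore contains no stable pair.

If $f$ is a subshift or satisfies Axiom A, this limit set is finite by Lemma
\ref{pairs}.  So $x$ is forward or backward asymptotic to a periodic orbit.
Conversely, for such $f$ the convergence to a periodic orbit is exponential.
The potential is then a summable perturbation of a periodic one on a
half-line, and trace class perturbations preserve the absolutely continuous
spectrum.
\qed

\subsection{Proof of Theorem \ref{weak}}

Let $p=(x,x')$ and $v \in C^\alpha$.  Fix a rational $\delta$ as in Theorem
\ref{vanish}, and let $\gamma=\alpha \delta/5$.  For $z \in [-2,2]$ the norms
$\|A^{z,0}_n\|$ grow at most linearly.  So there are $N \geq 1$ and
$\epsilon>0$ such that $\sup_X \|A^{z,\lambda v}_N\|<e^{\gamma N}$ whenever
$z$ is within $\epsilon$ of $[-2,2]$ and $\sup |\lambda v|<\epsilon$.  Let
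$\Omega$ be the connected open set of such $z$ which lie in $\H$.  By Lemma
\ref{regular}, $F(\lambda v,z,p)$ is defined for all these $z$ and real
$\lambda$, and is holomorphic near each such $(\lambda,z)$.

For $\lambda=0$ we have $F=0$, $\kappa=1$ and $c_n=c'_n=\zeta^{2n+2}$, where
$z=\zeta+\zeta^{-1}$ and $|\zeta|>1$.  By (\ref{dF}),
\[
\partial_\lambda F(\lambda v,z,p)|_{\lambda=0}=
\sum_{n \in \Z} \big(v(x'_n)-v(x_n)\big) \zeta^{2n+2}.
\]
This Laurent series converges in the annulus $1<|\zeta|<e^{5 \gamma/2}$, and
it has a non-zero coefficient.  So it is non-zero at some $z_0 \in \Omega$,
and $F(\lambda v,z_0,p) \neq 0$ for all small $\lambda \neq 0$.

Fix such a $\lambda$, and suppose that $Z=\{E \in \R,\, L(\mu,E-\lambda
v)=0\}$ has positive measure.  Every $E \in Z$ satisfies $|E| \leq 2+\sup
|\lambda v|<2+\epsilon$.  By Lemma \ref{kotani} and Theorem \ref{vanish},
$F(\lambda v,\cdot,p)$ vanishes on a disk contained in $\Omega$.  It then
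vanishes on all of $\Omega$, and in particular at $z_0$, a contradiction.
\qed

\end{document}
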